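# Binary Codes List Decodable to Capacity in Subexponential Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct explicit binary codes of length $N$ and rate $1-H(\rho)-\varepsilon$ that can be list decoded from a $\rho$ fraction of worst-case errors in deterministic time $2^{N^{1-\varepsilon/4}}$. The code is a Reed–Solomon code over a prime field with its symbols written in binary. A random subcode has list size $O(1/\varepsilon)$. The same holds over every fixed alphabet.

The main tool is a soft-decision form of hidden-derivative interpolation that attains the entropy threshold. We prove it on algebraic curves, which also gives two polynomial-time results with constant list size. The first is explicit binary codes decodable to half the Gilbert–Varshamov distance at every rate. The second is explicit linear codes decodable to radius $1-R-\varepsilon$ over alphabets of size $2^{O(1/\varepsilon)}$. Finally, we construct lattice packings of density $2^{-(1+\varepsilon)n}$ in deterministic subexponential time.

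## 1. Introduction

Let $H_A$ be the $A$-ary entropy function, and write $H=H_2$. Over an alphabet of size $A$, the list-decoding capacity at relative radius $\rho$ is $1-H_A(\rho)$. At any larger rate, some Hamming ball contains exponentially many codewords. At rate $1-H_A(\rho)-\varepsilon$, random codes have lists of size $O(1/\varepsilon)$ [ZP]. Attaining this rate constructively, above all for binary codes, is a central problem of list decoding.

### 1.1 Previous results

**Large alphabets.** Here capacity means radius $1-R-\varepsilon$ at rate $R$. Guruswami and Rudra attained it with folded Reed–Solomon codes [GR08]. Brakensiek, Chen, Putterman, Zhang and Zheng [BCPZZ] attained it with ordinary Reed–Solomon codes over prime fields, by interpolating with "hidden derivatives". Jeronimo [Jer] refined their result and extended it to list recovery from input lists of bounded size. See also [HKS].

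**Constant alphabets.** Building on [GX], Guo and Ron-Zewi [GRZ] reached radius $1-R-\varepsilon$ with alphabet size $(1/\varepsilon)^{O(1/\varepsilon^2)}$. For input lists of size $\ell$, the recent construction of [BCC+] has alphabet size $(\ell/\varepsilon)^{O(\ell/\varepsilon^2)}$ and output lists of size $\mathrm{poly}(\ell/\varepsilon)$.

**Binary codes.** At intermediate rates, the benchmark for polynomial-time list decoding is the Blokh–Zyablov rate [GR09],
$$R_{\rm BZ}(\rho)=1-H(\rho)-\rho\int_0^{1-H(\rho)}\frac{dt}{H^{-1}(1-t)}.$$
Randomized constructions decodable to half the Gilbert–Varshamov distance are known at very low rates [GI]. Concatenated codes with random inner codes reach capacity combinatorially [GR10].

To our knowledge, no binary codes approaching capacity, explicit or random, were known to be decodable from worst-case errors in time $2^{o(N)}$. Nor were explicit ones known to have lists of size $2^{o(N)}$.

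### 1.2 New results

A code is *explicit* if it can be constructed and encoded in deterministic polynomial time. Parameters such as $\rho$ and $\varepsilon$ are fixed rational numbers.

**Theorem 1 (capacity over every fixed alphabet).** Fix $A\ge2$, $0<\rho<1-1/A$ and $0<\varepsilon<1-H_A(\rho)$. For all large $N$ the following hold.

(a) There is an explicit $A$-ary code of length $N$ and rate at least $1-H_A(\rho)-\varepsilon$ with a deterministic decoder that lists all codewords within distance $\rho N$ of any word. The running time, and hence the list size, is at most $2^{N^{1-\varepsilon/4}}$.

(b) A randomized polynomial-time algorithm outputs a polynomial-time encoder for a subcode satisfying the same rate bound. With probability $1-2^{-\Omega(N)}$, every ball of radius $\rho N$ contains at most $\lceil5/\varepsilon\rceil$ words of this subcode.

In the next two theorems the codes form infinite families and the list size is independent of the length. Decoding is deterministic and takes polynomial time, with an absolute constant as exponent.

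**Theorem 2 (binary codes in polynomial time).** For $0<\rho<1/4$ and $0<\varepsilon<1-H(2\rho)$, there are explicit binary codes of rate at least $1-H(2\rho)-\varepsilon$ that are list decodable from a $\rho$ fraction of errors.

This beats the Blokh–Zyablov rate for small and moderate $\rho$ (numerically, up to about $0.12$):

| $\rho$ | Blokh–Zyablov | Theorem 2 | Theorem 1 (capacity) |
|---|---|---|---|
| 0.01 | 0.778 | 0.859 | 0.919 |
| 0.05 | 0.446 | 0.531 | 0.714 |
| 0.10 | 0.252 | 0.278 | 0.531 |

**Theorem 3 (optimal alphabet size).** For $0<R<1$, $0<\varepsilon\le1-R$ and $\ell\ge1$, there are explicit linear codes of rate at least $R$ over a field of size $(2\ell)^{O(1/\varepsilon)}$ with the following property. Given a set of $\ell$ symbols for each position, one can list all codewords that lie in these sets in at least an $R+\varepsilon$ fraction of positions.

For fixed $R$, the usual averaging bound shows that this alphabet size is optimal up to the constant in the exponent. Our constant list size is much larger than that of [BCC+].

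**Theorem 4 (lattices).** For every $\varepsilon\in(0,1)$ there are $\gamma>0$ and a deterministic algorithm that, for all large $n$, outputs in time $2^{n^{1-\gamma}}$ a basis of a lattice in $\mathbb R^n$ with packing density at least $2^{-(1+\varepsilon)n}$.

This approaches the Minkowski–Hlawka exponent. The earlier deterministic constructions we know at this density, such as [Rus], use at least exponential time.

We do not obtain polynomial-time decoding at binary capacity, and we do not derandomize Theorem 1(b).

### 1.3 Soft decoding

All four results follow from two soft-decoding theorems. Throughout, $\eta$ and $\theta$ are rational, $M,d,k,n$ are integers, and
$$0<\eta\le\tfrac1{10},\qquad \eta\le\theta<1,\qquad M\ge2,\qquad D=M/\eta,\qquad d\ge D\ln D,\qquad \eta n\le k<n .$$
In applications we take $d=O(D\ln D)$.

A *soft input* consists of functions $\mu_1,\dots,\mu_n:\mathbb F_q\to\mathbb Q_{\ge0}$ with $\sum_y\mu_i(y)\le1$ for each $i$. The *score* of $c\in\mathbb F_q^n$ is
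$$\operatorname{sc}(c)=\sum_{i=1}^n\ln\bigl(\theta+(1-\theta)M\mu_i(c_i)\bigr).$$
Call $c$ *likely* if
$$\operatorname{sc}(c)\ge k\ln M+9\eta n .$$
This is the likelihood-ratio threshold of a random code with $M^k$ words over an alphabet of size $M$. Running times below omit a polynomial in the bit length of the input.

**Theorem 5.** Let $p\ge n$ be prime and suppose $3d\le\eta n$. Consider the Reed–Solomon code of polynomials of degree at most $k$ on any $n$ distinct points of $\mathbb F_p$. Every soft input has at most $p^{2d+5}$ likely codewords. They can be found deterministically in time $2^{O(d/\eta)}p^{O(d)}$.

For example, fix the rate $R=k/n$, take $\theta=1/2$, and let each $\mu_i$ be uniform on a set of size $\ell$. A codeword lying in all these sets is likely once $M^{1-R}\ge6\ell$. So for $n=p$, the output list is subexponential whenever $\ell\le p^{1-R-\varepsilon}$. The exponent $1-R$ is sharp, since random sets of size $p^{1-R+\varepsilon}$ contain at least $p^{\varepsilon n}$ codewords on average.

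**Theorem 6.** Let $p$ be a prime with $3d\le\eta(p-1)$, let $q=p^2$, and let $n=2(p-1)2^\nu$ with $\nu\ge1$. There is an $\mathbb F_q$-linear code of length $n$ and dimension at least $k-\eta n$ in which every soft input has $O_p(1)$ likely codewords. The code can be constructed, and the likely codewords found, deterministically in time $O_p(n^{O(1)})$.

Theorem 5 allows $M$ to be almost the field size, which gives capacity. Theorem 6 allows $M$ to be almost the square root of the field size, which accounts for the factor $2$ in Theorem 2.

**Sources of the method.** Hidden derivatives and the backward Taylor identity come from [BCPZZ], who credit a first-order version to a better.codes submission by the user nasqret. Unequal multiplicities come from [GS, KV], and the root finding in Section 3 is Kopparty's [Kop]. Section 5 combines reduction at a place of large degree, as in [PV], with an adaptation of variety-evasive sets [DKL].

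The main new step is the dimension count in Section 2. We average the surplus of unknowns over equations across all interpolation spaces, with geometric weights. The average is computed from a product formula and gives the entropy threshold. A harmonic sum like the one that produces $\ln M$ appears in [BCPZZ] and in Demailly's work on jet differentials [Dem].

## 2. Interpolation at the entropy threshold

We use standard facts on function fields [Sti]. Let $F/\mathbb F_q$ be a function field of characteristic $p$ and genus $g\le n$, with distinct rational places $P_\infty,P_1,\dots,P_n$. Write $L(t)$ for the Riemann–Roch space $L(tP_\infty)$, so that $\dim L(t)\ge t+1-g$ for every integer $t$. We identify $f\in L(k)$ with its codeword $(f(P_1),\dots,f(P_n))$. This map is injective because $k<n$.

Assume we have $x\in F$, an effective divisor $E$ avoiding $P_1,\dots,P_n$, and an integer $\kappa\ge\max(1,\deg E)$ such that:

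1. $x-x(P_i)$ is a local parameter at $P_i$ for each $i$.
2. With $\partial=d/dx$, we have $\partial^jf\in L(kP_\infty+jE)$ for all $f\in L(k)$ and $j\ge0$.

For Theorems 1, 4 and 5, only the Reed–Solomon case is needed. There $F=\mathbb F_p(x)$, the space $L(t)$ consists of the polynomials of degree at most $t$, and $g=0$, $E=0$, $\kappa=1$.

For $j\le d<p$ put $f^{[j]}=\partial^jf/j!$, and let $Jf=(f^{[0]},\dots,f^{[d]})$.

**Proposition 7.** Suppose $d<p$ and $\kappa D\le\eta n$. For every soft input there is a nonzero $Q\in F[Y_0,\dots,Y_d]$ such that $Q(Jf)=0$ for every likely $f\in L(k)$. It has total degree at most $U$ and coefficients in $L(B')$, for some integers $U,B'\ge0$ with $B'+Uk\le2nd$. In particular, $U\le2d/\eta$.

*Proof.* **Step 1: parameters.** Choose nonnegative integers $h$ and $m_i(y)$, for $i\le n$ and $y\in\mathbb F_q$, with
$$0\le h-D\ln\frac1\theta\le2,\qquad 0\le D\ln\Bigl(1+\frac{1-\theta}{\theta}M\mu_i(y)\Bigr)-m_i(y)\le2. \tag{1}$$
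Then $m_i(y)\le D\ln(M/\theta)\le d$. Choose an integer $B$ with $B_0\le B\le B_0+2$, where
$$B_0=nh+k(D\ln M+2M)+3\kappa D^2+g.$$
Since $\kappa D^2\le\eta nD=Mn$, we have
$$B\le nh+kD\ln M+5Mn+n+2. \tag{2}$$
Using $h\le D\ln(1/\eta)+2$ and $D\ge10M\ge20$, this gives $B\le nD\ln D+5Mn+5n\le2nd$.

If $f$ is likely, then (1) gives
$$\sum_i m_i(f(P_i))\ \ge\ D\operatorname{sc}(f)+nh-4n\ \ge\ nh+kD\ln M+9Mn-4n\ >\ B. \tag{3}$$
The last inequality follows from (2) and $M\ge2$.

**Step 2: the linear system.** The *weight* of a monomial $Y^{\mathbf e}=\prod_{j=0}^dY_j^{e_j}$ is $\operatorname{wt}(\mathbf e)=\sum_jje_j$. Let $\Phi(U,W)$ count the monomials of degree at most $U$ and weight at most $W$. Let $\Phi_0(U,W)$ count those among them that do not involve $Y_0$. Both counts are zero for $W<0$.

For integers $U,W\ge0$ put $B'=B-Uk-W\kappa$. Consider the polynomials $Q=\sum Q_{\mathbf e}Y^{\mathbf e}$ supported on these $\Phi(U,W)$ monomials, with $Q_{\mathbf e}\in L(B')$. They form an $\mathbb F_q$-space of dimension at least $\Phi(U,W)(B'+1-g)$.

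At each $P_i$, expand the coefficients as power series in $T=x-x(P_i)$ and impose two sets of linear conditions.

**(A)** For every $\mathbf e$, $\ \operatorname{ord}_{P_i}Q_{\mathbf e}\ge\operatorname{wt}(\mathbf e)-W+h$.

**(B)** For every $y\in\mathbb F_q$, in the ring $\mathbb F_q[[T]][Y_1,\dots,Y_d]$,
$$Q\Bigl(y-\sum_{j=1}^d(-T)^jY_j,\ Y_1,\dots,Y_d\Bigr)\equiv0\pmod{T^{m_i(y)}}.$$

Every solution $Q$ vanishes at $Jf$ for every likely $f$. To see this, use the backward Taylor identity
$$\sum_{j=0}^d(-T)^jf^{[j]}\equiv f(P_i)\pmod{T^{d+1}},$$
which follows from the binomial theorem applied to each power of $T$. Together with (B), it shows that $Q(Jf)$ vanishes to order at least $m_i(f(P_i))$ at $P_i$. On the other hand, $Q(Jf)$ lies in $L((B'+Uk)P_\infty+WE)$, and this divisor has degree at most $B$. By (3), $Q(Jf)=0$.

**Step 3: counting equations.** Condition (A) at $P_i$ consists of
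$$\sum_{\mathbf e}\max\{0,\operatorname{wt}(\mathbf e)-W+h\}=\sum_{t=1}^h\bigl(\Phi(U,W)-\Phi(U,W-t)\bigr)$$
equations. It says that every term $T^tY^{\mathbf e}$ of $Q$ satisfies $\operatorname{wt}(\mathbf e)-t\le W-h$.

The substitution in (B) replaces $Y_0$ by a combination of $1$ and the terms $T^jY_j$. It therefore preserves this inequality, and it does not increase the degree in the $Y_j$. After the substitution, the coefficient of $T^t$ is thus supported on a set of $\Phi_0(U,W-h+t)$ monomials. So (A) and (B) together impose at most
$$C_i(U,W)=\sum_{t=1}^h\bigl(\Phi(U,W)-\Phi(U,W-t)\bigr)+\sum_y\sum_{t=0}^{m_i(y)-1}\Phi_0(U,W-h+t)$$
equations at $P_i$.

**Step 4: averaging over $U$ and $W$.** Put $u=1-1/M$ and $z=e^{-1/D}$. For a function $\phi$ of polynomial growth, write
$$\langle\phi\rangle=\sum_{U,W\ge0}u^Uz^W\phi(U,W).$$
Then
$$Z:=\langle\Phi\rangle=\frac1{(1-u)(1-z)}\prod_{j=0}^d\frac1{1-uz^j},\qquad \langle\Phi_0\rangle=(1-u)Z=\frac ZM .$$
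For $\phi\in\{\Phi,\Phi_0\}$ and any integer $t$, we have $\langle\phi(U,W-t)\rangle\le z^t\langle\phi\rangle$, with equality if $t\ge0$.

Let $\zeta=z/(1-z)$. By (1), $z^h\le\theta$ and $z^{-m_i(y)}-1\le\frac{1-\theta}\theta M\mu_i(y)$. Summing geometric series gives
$$\begin{aligned}
\frac{\langle C_i\rangle}Z&\le h-\zeta(1-z^h)+\frac{\zeta z^h}M\sum_y\bigl(z^{-m_i(y)}-1\bigr)\\
&\le h-\zeta(1-z^h)+\zeta z^h\,\frac{1-\theta}\theta\ =\ h-\zeta\Bigl(1-\frac{z^h}\theta\Bigr)\ \le\ h .
\end{aligned}$$

Next, differentiate $\ln Z$ with respect to $u$ and to $z$, and bound sums of decreasing functions by integrals:
$$\frac{\langle U\Phi\rangle}Z=\frac{2u}{1-u}+\sum_{j=1}^d\frac{uz^j}{1-uz^j}\le2M+\int_0^\infty\frac{ue^{-t/D}}{1-ue^{-t/D}}\,dt=2M+D\ln M,$$
$$\frac{\langle W\Phi\rangle}Z=\zeta+\sum_{j=1}^d\frac{juz^j}{1-uz^j}\le D+\int_0^\infty\frac{t\,dt}{e^{t/D}-1}=D+\frac{\pi^2}6D^2\le3D^2 .$$

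These three estimates give
$$\Bigl\langle\Phi\cdot(B-Uk-W\kappa+1-g)-\sum_iC_i\Bigr\rangle\ge Z\,(B+1-B_0)>0 .$$
Hence for some $(U,W)$ we have $\Phi(U,W)(B'+1-g)>\sum_iC_i(U,W)$, and the system has a nonzero solution. For this pair $B'\ge0$, since each $C_i\ge0$. Finally, $B'+Uk\le B\le2nd$. ∎

To compute $Q$, try all pairs $(U,W)$ with $B'\ge0$. There are $\mathrm{poly}(n,d)$ pairs. Since $\Phi(U,W)\le2^{U+d+1}$, each linear system has size $2^{O(d/\eta)}\mathrm{poly}(n,q)$.

We also need the standard reduction to nonsingular solutions.

**Lemma 8.** Let $Q\in F[Y_0,\dots,Y_d]$ be nonzero of total degree less than $p$. By repeated partial differentiation of $Q$ one obtains fewer than $p$ triples $(G,S,r)$, with $G\in F[Y_0,\dots,Y_r]$ and $S=\partial G/\partial Y_r\ne0$, with the following property. Every $f$ with $Q(Jf)=0$ satisfies
$$G(Jf)=0,\qquad S(Jf)\ne0 \tag{4}$$
for one of these triples.

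*Proof.* Put $G_0=Q$. While $G_t\notin F$, let $Y_{r_t}$ be its variable of highest index and put $G_{t+1}=\partial G_t/\partial Y_{r_t}$. All these polynomials are nonzero, because their degrees are less than $p$. After fewer than $p$ steps we reach a nonzero element of $F$. Given $f$, take the last $t$ with $G_t(Jf)=0$ and use $(G_t,G_{t+1},r_t)$. ∎

## 3. Reed–Solomon codes: proof of Theorem 5

The hypothesis $3d\le\eta n$ gives $D\le\eta n$ and $2d/\eta<n\le p$. So Proposition 7 and Lemma 8 apply, and every likely $f$ satisfies (4) for one of fewer than $p$ known triples.

The polynomial $S(Jf)\in\mathbb F_p[x]$ is nonzero and has degree at most $B'+Uk\le2nd<p^2$. It is therefore nonzero at some $\alpha\in\mathbb F_{p^2}$. Write $f(\alpha+T)=\sum_jf_jT^j$, so that
$$f^{[j]}(\alpha+T)=\sum_{t\ge0}\binom{t+j}jf_{t+j}T^t .$$
For $t\ge1$, the coefficient of $T^t$ in the identity $G(Jf)=0$ reads
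$$S(Jf)(\alpha)\binom{t+r}rf_{t+r}+(\text{a polynomial in }f_0,\dots,f_{t+r-1})=0 .$$
The value $S(Jf)(\alpha)$ is determined by $\alpha,f_0,\dots,f_r$. The binomial coefficient is nonzero when $t+r\le k<p$. Hence $\alpha,f_0,\dots,f_r$ determine $f$, and its coefficients can be computed one at a time.

Try every triple, every $\alpha\in\mathbb F_{p^2}$, and all $f_0,\dots,f_r\in\mathbb F_{p^2}$ for which this value of $S$ is nonzero. This produces at most $p\cdot p^2\cdot p^{2(d+1)}=p^{2d+5}$ candidates. Keep those that lie in $\mathbb F_p[x]$, have degree at most $k$, and are likely. The total time is $2^{O(d/\eta)}p^{O(d)}$. ∎

## 4. Capacity over fixed alphabets, and lattices

### Proof of Theorem 1

In this proof $H$ denotes $H_A(\rho)$.

**The code.** Let $b$ be the least integer with $bA^b\ge2N$. Put $n=\lfloor N/b\rfloor$ and choose a prime $p$ with $A^b/2<p\le A^b$. Then $n<p\le A^b=O(n)$. Put
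$$k=\lfloor(1-H-\varepsilon/2)n\rfloor .$$
Encode $f\in\mathbb F_p[x]$ of degree at most $k$ by writing each of $f(1),\dots,f(n)\in\{0,\dots,p-1\}$ with $b$ digits in base $A$. Pad with zeros to length $N$. This code is explicit and has rate $1-H-\varepsilon/2-o(1)$.

**The decoder.** Given a received word, let $\Delta_i(y)$ be the Hamming distance between its $i$-th block and the digit string of $y\in\mathbb F_p$. Define
$$\mu_i(y)=\Bigl(\frac\rho{A-1}\Bigr)^{\Delta_i(y)}(1-\rho)^{b-\Delta_i(y)} .$$
Over all $A^b$ digit strings these numbers sum to $1$, so this is a soft input. Since $\rho/(A-1)<1-\rho$, any $f$ whose encoding is within distance $\rho N$ of the received word satisfies
$$\prod_i\mu_i(f(i))\ge\Bigl(\frac\rho{A-1}\Bigr)^{\rho N}(1-\rho)^{(1-\rho)N}=A^{-HN}.$$

Take $\theta=1/2$, $\eta=\varepsilon/10$ and $M=\lfloor A^{(1-\varepsilon/3)b}\rfloor$. Then $d=O(n^{1-\varepsilon/3}\log n)$, so the hypotheses of Theorem 5 hold for large $N$. For $f$ as above,
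$$\begin{aligned}
\operatorname{sc}(f)-k\ln M&\ge(n-k)\ln M-n\ln2-HN\ln A\\
&\ge\bigl((H+\varepsilon/2)(1-\varepsilon/3)-H-o(1)\bigr)N\ln A\\
&\ge(\varepsilon/6-o(1))N\ln A .
\end{aligned}$$
This exceeds $9\eta n$ because $n=o(N)$. So $f$ is likely.

Theorem 5 lists all likely codewords in time $\exp(O(n^{1-\varepsilon/3}\log^2n))$, and we discard those that are too far from the received word. For large $N$ the total time is at most $K:=2^{N^{1-\varepsilon/4}}$. This proves (a).

**Constant lists.** We use standard pre-coding by a hash function. Put $t=\lceil\varepsilon n/4\rceil$ and $L=\lceil5/\varepsilon\rceil$. Choose $\psi:\mathbb F_p^{k+1-t}\to\mathbb F_p^t$ from an $(L+1)$-wise independent family. For instance, take a random polynomial of degree at most $L$ over $\mathbb F_{p^{k+1}}$, composed with a linear injection and a linear surjection.

Keep the polynomials $f$ whose coefficient vectors have the form $(v,\psi(v))$. This subcode has rate $1-H-3\varepsilon/4-o(1)$.

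By (a), a fixed ball contains at most $K$ words of the original code. Any $L+1$ distinct words all survive with probability at most $p^{-t(L+1)}$. So the probability that some ball retains $L+1$ words is at most
$$A^N(Kp^{-t})^{L+1}=A^{N-(L+1)(\varepsilon/4-o(1))N}\le A^{-(1/4-o(1))N}.$$
This proves (b). ∎

### Proof of Theorem 4

Put $\theta=\eta=\varepsilon/30$, $\sigma=1/\eta$ and $C=\ln\sigma+1/2$. Choose a rational $\gamma\in(0,1/4)$ with $(C+13\eta)/(1-2\gamma)\le C+14\eta$. Take a prime $p\in[n,2n]$ and put $M=\lceil n^{1-2\gamma}\rceil$. Choose $k$ with
$$0\le(n-k)-\frac{(C+13\eta)n}{\ln M}\le2 .$$
Let $\Lambda_0\subseteq\mathbb Z^n$ consist of the vectors that reduce modulo $p$ to words of the Reed–Solomon code of degree at most $k$. Then
$$\det\Lambda_0=p^{n-k-1}\le e^{(C+14\eta+o(1))n}.$$

Represent $\mathbb F_p$ by the integers in $(-p/2,p/2)$. Let $\mu_i(y)$ be $e^{-\pi y^2/\sigma^2}/(1+\sigma)$, rounded down to a rational number within a factor $e^\eta$. This is a soft input because $\sum_{y\in\mathbb Z}e^{-\pi y^2/\sigma^2}\le1+\sigma$.

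Call $v\in\Lambda_0$ *short* if $0<\|v\|\le\varrho$, where $\varrho=\sigma\sqrt{n/(2\pi)}$. For large $n$ we have $\varrho<p/2$, so short vectors have distinct nonzero reductions modulo $p$. Such a reduction has score at least
$$n\bigl(\ln M+\ln(1-\eta)-\eta-\ln(1+\sigma)-\tfrac12\bigr)\ge n\ln M-(C+4\eta)n\ge k\ln M+9\eta n .$$
Theorem 5 therefore lists all short vectors, and there are at most $p^{2d+5}$ of them.

A random linear form on $\mathbb F_p^n$ vanishes on a given nonzero vector with probability $1/p$. By the method of conditional expectations, we can find a form that vanishes on at most a $1/p$ fraction of the short vectors. Repeating this on the survivors, we obtain at most $2d+6$ forms whose common kernel contains no short vector.

These forms define a sublattice $\Lambda\subseteq\Lambda_0$ of index at most $p^{2d+6}=e^{o(n)}$ and minimum distance greater than $\varrho$. A basis is found by linear algebra. The total time is $\exp(O(n^{1-2\gamma}\log^2n))\le2^{n^{1-\gamma}}$.

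By Stirling's formula, a ball of radius $\varrho/2$ has volume $2^{-n}e^{(C-o(1))n}$. So $\Lambda$ has density at least $2^{-n}e^{-(14\eta+o(1))n}\ge2^{-(1+\varepsilon)n}$. ∎

## 5. Fields of constant size: proof of Theorem 6

When $p$ is fixed and $k$ grows, a differential equation can have exponentially many solutions in $L(k)$. We will define one linear subcode that meets each solution set arising from Proposition 7 in boundedly many points. The hypothesis of Theorem 6 implies $p>4$ and $d+2\le p$.

### 5.1 The curves

Put $s=2^\nu$, so that $n=2(p-1)s$. Let
$$F=\mathbb F_q(x_0,\dots,x_\nu),\qquad x_{i+1}^2=\frac{x_i^2+1}{2x_i},\qquad x=x_0 .$$
We use the following results of Garcia, Stichtenoth and Rück [GSR], valid for $q=p^2$ with $p$ odd.

- The extension $F/\mathbb F_q(x)$ is tame of degree $s$, and the pole of $x$ is totally ramified. Let $P_\infty$ be the place above it.
- All other ramification lies above the zeros of $x^5-x$.
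- There are $2(p-1)$ rational places of $\mathbb F_q(x)$, distinct from these six places, that split completely. Let $P_1,\dots,P_n$ be the places above them.

The Hurwitz formula gives $2g-2\le-2s+6s$, so $g\le2s+1\le n$. Assumption 1 of Section 2 holds because the $P_i$ are unramified.

Let $E$ be the zero divisor of $x^5-x$, and put $\kappa=\deg E=5s$. We check assumption 2 place by place.

- At a place of multiplicity $t$ in $E$, tameness gives $\operatorname{ord}(dx)=t-1$. So $\partial$ lowers orders by at most $t$.
- At $P_\infty$ we have $\operatorname{ord}(dx)=-s-1$. So $\partial$ does not lower orders.
- At every other place $\operatorname{ord}(dx)=0$. So $\partial$ preserves regularity.

Moreover, $\kappa D\le5s\eta(p-1)/3\le\eta n$ and $2d/\eta<p$. Hence Proposition 7 and Lemma 8 apply.

### 5.2 A place of large degree

The norm computation in the next proof is familiar from iterative constructions of irreducible polynomials [Coh].

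**Lemma 9.** One can find a place $\mathfrak P$ of $F$ of degree $2s$, unramified over $\mathbb F_q(x)$. If $\mathbb K$ is its residue field, then the $\mathbb F_q$-linear map
$$\xi:L(k)\to\mathbb K^p,\qquad \xi_j(f)=\partial^jf\bmod\mathfrak P\quad(0\le j<p)$$
is injective.

*Proof.* Apply the Hasse bound to the curve $Y^2=2X(X^2+1)$ over $\mathbb F_{q^2}$. It shows that at least $(q^2-2q-3)/2>0$ elements $a_0\in\mathbb F_{q^2}^*$ make $\beta_0=(a_0^2+1)/(2a_0)$ a nonsquare. Find one by exhaustive search. Every element of $\mathbb F_q$ is a square in $\mathbb F_{q^2}$, so $a_0$ has degree $2$ over $\mathbb F_q$.

Let $\varpi(x)$ be the minimal polynomial of $a_0$, and let $\mathfrak P$ be a zero of $\varpi$ in $F$. Write $a_i$ for the residue of $x_i$, and put $K_i=\mathbb F_q(a_0,\dots,a_i)$ and $\beta_i=(a_i^2+1)/(2a_i)$.

Suppose $\beta_i$ is a nonsquare in $K_i$. Then $a_{i+1}=\sqrt{\beta_i}$ is finite and nonzero, and $[K_{i+1}:K_i]=2$. Since $-1$ is a square in $\mathbb F_q$, we have $\beta_i\ne-1$, and
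$$\operatorname{Norm}_{K_{i+1}/K_i}(\beta_{i+1})=\frac{(\beta_i+1)^2}{-4\beta_i}$$
is a nonsquare in $K_i$. So $\beta_{i+1}$ is a nonsquare in $K_{i+1}$.

By induction, $[K_\nu:K_0]=s=[F:\mathbb F_q(x)]$. Hence $\mathfrak P$ is the only place above $\varpi$, it is unramified, and it has degree $2s$.

Now $\varpi$ is a local parameter at $\mathfrak P$, and $\partial\varpi$ is a unit there. If $\operatorname{ord}_{\mathfrak P}f=j$ with $0\le j<p$, then $\partial^jf$ is a unit at $\mathfrak P$. Thus $\xi(f)=0$ implies $\operatorname{ord}_{\mathfrak P}f\ge p$. Since $p\deg\mathfrak P=2ps>n>k$, this forces $f=0$. ∎

### 5.3 The subcode

Put $\Gamma=q^{2p}$. Our code consists of those $f\in L(k)$ for which $(X_0,\dots,X_{p-1})=\xi(f)$ satisfies
$$\sum_{j=0}^{p-1}j^{\,i}X_j^{\Gamma^j}=0\qquad(i=0,\dots,d), \tag{5}$$
where $0^0=1$. These equations are $\mathbb F_q$-linear and take values in $\mathbb K$. So the code has dimension at least
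$$k+1-g-2s(d+1)\ \ge\ k-\frac{(d+2)n}{p-1}\ \ge\ k-\eta n .$$

**Lemma 10.** Fix a triple $(G,S,r)$ from Lemma 8. For every $I\subseteq\{0,\dots,p-1\}$ of size $d+2$, there is a nonzero $R_I\in\mathbb K[X_j:j\in I]$, of degree less than $\Gamma$ in each variable, such that $R_I(\xi(f))=0$ for all $f\in L(k)$ satisfying (4).

*Proof.* Let $G^\partial$ be obtained by applying $\partial$ to the coefficients of $G$. Extend $\partial$ to a derivation $\delta$ of $F[Y_0,\dots,Y_r,1/S]$ by
$$\delta Y_j=(j+1)Y_{j+1}\quad(j<r),\qquad \delta Y_r=-\frac1S\Bigl(G^\partial+\sum_{j<r}(j+1)Y_{j+1}\frac{\partial G}{\partial Y_j}\Bigr).$$
Suppose $f$ satisfies (4). Differentiating $G(Jf)=0$ shows that evaluation at $Jf$ carries $\delta$ to $\partial$. Hence $\partial^jf=(\delta^jY_0)(Jf)$ for all $j$.

The operator $S\delta$ preserves polynomials and raises their degree by at most $p$. By induction, $S^{2j}\delta^jY_0$ is a polynomial of degree at most $1+2pj$. So for $j<p$ we can write $\delta^jY_0=\Pi_j/S^{2p}$, where both $\Pi_j$ and $S^{2p}$ have degree at most $3p^2$.

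We seek a polynomial $R$ over $F$ in $d+2$ variables, of degree less than $\Gamma$ in each, with
$$R\bigl((\Pi_j/S^{2p})_{j\in I}\bigr)=0 .$$
There are $\Gamma^{d+2}$ unknown coefficients. After multiplication by $S^{2p(d+2)\Gamma}$, the left side is a polynomial of degree at most $3p^3\Gamma$ in at most $d+1$ variables. This gives at most $(4p^3\Gamma)^{d+1}$ linear equations over $F$. Since $\Gamma=p^{4p}>(4p^3)^{d+1}$, a nonzero solution $R$ exists.

Scale $R$ so that the least $\mathfrak P$-adic order of its coefficients is $0$, and let $R_I$ be its reduction modulo $\mathfrak P$. All $\partial^jf$ are regular at $\mathfrak P$, so $R_I(\xi(f))=0$. ∎

**Lemma 11.** The equations (5), together with $R_I=0$ for all $I$, have at most $\Gamma^{p^2}$ solutions in $\overline{\mathbb K}^{\,p}$.

*Proof.* Suppose the solution set contains an irreducible affine curve. Its function field has a place at which some coordinate $X_j$ has a pole. At this place put
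$$\omega=\min_j\ \Gamma^j\operatorname{ord}(X_j)<0 .$$

The terms of order $\omega$ in (5) give a linear dependence among the columns $(j^i)_{0\le i\le d}$ for those $j$ that attain the minimum. Any $d+1$ of these Vandermonde columns are independent. So the minimum is attained on some set $I$ of $d+2$ indices.

For $j\in I$ we have $\operatorname{ord}(X_j)=\omega\Gamma^{-j}$. A monomial $\prod_{j\in I}X_j^{e_j}$ therefore has order $\omega\sum_je_j\Gamma^{-j}$. For $0\le e_j<\Gamma$ these orders are all distinct, by uniqueness of base-$\Gamma$ expansions. Hence $R_I$ does not vanish on the curve, a contradiction.

So the solution set is finite. It is defined by equations of degree at most $\Gamma^p$ in $p$ variables, and Bézout's inequality gives the bound. ∎

Every likely codeword satisfies (4) for one of fewer than $p$ triples. By Lemmas 9–11, there are at most $p\,\Gamma^{p^2}=O_p(1)$ likely codewords.

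### 5.4 Running time

The residue $a_\nu$ lies outside $K_{\nu-1}$, which is the unique maximal proper subfield of $K_\nu$. So $a_\nu$ generates $K_\nu$, and therefore $F=\mathbb F_q(x,x_\nu)$. Successive resultants give an equation for $(x,x_\nu)$ of degree at most $s$ in each variable.

Given this plane model, standard algorithms compute Riemann–Roch bases, local expansions, valuations and residues in polynomial time [Hes]. The factorizations over finite fields that they require are deterministic in fixed characteristic [Ber]. A generator matrix of the code then follows by linear algebra.

The decoder has four steps.

1. Compute $Q$ and the triples of Lemma 8.
2. Compute the $R_I$. This takes $O_p(1)$ arithmetic operations, differentiations and reductions in $F$, on functions of degree $O_p(n)$.
3. Solve each system of Lemma 11 over $\mathbb K$. Its size and degrees depend only on $p$. So elimination takes $O_p(1)$ operations in $\mathbb K$, followed by univariate root finding [Ber].
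4. Invert $\xi$ on each solution in its image, and keep the likely codewords.

Each step is deterministic and takes time $O_p(n^{O(1)})$. This proves Theorem 6. ∎

## 6. Polynomial-time applications

### Proof of Theorem 3

Take $\theta=1/2$, $\eta=\varepsilon/10$ and $M=(6\ell)^{\lceil2/\varepsilon\rceil}$. Let $p$ be the least prime with $3d\le\eta(p-1)$. Then $q=p^2=(2\ell)^{O(1/\varepsilon)}$.

Apply Theorem 6 with $k=\lceil(R+\eta)n\rceil$. The code has rate at least $R$, and $k\le(R+\varepsilon/2)n$ for large $n$. Let $\mu_i$ be uniform on the $i$-th input set. A codeword $c$ that lies in at least $(R+\varepsilon)n$ of the sets satisfies
$$\operatorname{sc}(c)-k\ln M\ \ge\ (R+\varepsilon)n\ln\frac M\ell-n\ln2-k\ln M\ \ge\ n\Bigl(\frac\varepsilon2\ln M-\ln(2\ell)\Bigr)\ \ge\ n\ln3 .$$
This exceeds $9\eta n$, so $c$ is likely and the decoder finds it. ∎

### Proof of Theorem 2

Put
$$\lambda=\frac{2\rho}{1-2\rho},\qquad \tau=1+\log_2(1-2\rho),\qquad R_0=1-H(2\rho).$$
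Then $\lambda,\tau\in(0,1)$, and direct calculation gives
$$\frac{1+\lambda}2=2^{-\tau},\qquad \tau-R_0=2\rho\log_2\frac1\lambda .$$
Let $p$ be a large constant prime, $q=p^2$ and $b=\lceil(\log_2q)/\tau\rceil$. In this proof $o(1)$ refers to $p\to\infty$.

**The inner code.** Let $\Delta$ denote Hamming distance. We claim there is an injection $\varphi:\mathbb F_q\to\{0,1\}^b$ with
$$\Sigma_w:=\sum_y\lambda^{\Delta(\varphi(y),w)}\le b+2\qquad\text{for all }w\in\{0,1\}^b. \tag{6}$$
Choose $\varphi$ uniformly among all injections. Each summand has mean $2^{-\tau b}\le1/q$. The inequality $2^t\le1+t$ on $[0,1]$, followed by Maclaurin's inequality, gives
$$\mathbb E\,2^{\Sigma_w}\le\mathbb E\prod_y\bigl(1+\lambda^{\Delta(\varphi(y),w)}\bigr)\le(1+1/q)^q\le e .$$
By Markov's inequality and a union bound, (6) fails with probability at most $2^b\cdot e\cdot2^{-b-2}<1$. Since $b$ is constant, we can find $\varphi$ by exhaustive search.

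**The outer code.** Take $\theta=1/2$, $\eta=\varepsilon/10$ and $M=\lfloor p/\ln^2p\rfloor$. For large $p$ we have $3d\le\eta(p-1)$ and $\log_2M=(\tau/2-o(1))b$.

Apply Theorem 6 with $k=\lfloor(R_0-\varepsilon/2)n/\tau\rfloor$, which lies in $[\eta n,n)$. Encode each symbol by $\varphi$. The resulting binary code has length $nb$ and rate at least
$$\frac{(k-\eta n)\log_2q}{nb}\ge R_0-\frac\varepsilon2-\eta-o(1)\ge R_0-\varepsilon .$$

**Decoding.** Given received blocks $w_1,\dots,w_n$, put $\mu_i(y)=\lambda^{\Delta(\varphi(y),w_i)}/(b+2)$. By (6) this is a soft input. If the encoding of $c$ is within distance $\rho nb$ of the received word, then
$$\begin{aligned}
\frac{\operatorname{sc}(c)-k\ln M}{\ln2}&\ge(n-k)\log_2M-\rho nb\log_2\frac1\lambda-n\log_2(2b+4)\\
&\ge nb\Bigl(\frac{\tau-R_0+\varepsilon/2}2-\frac{\tau-R_0}2-o(1)\Bigr)=\Bigl(\frac\varepsilon4-o(1)\Bigr)nb .
\end{aligned}$$
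For large $p$ this exceeds $9\eta n/\ln2$. So $c$ is likely, and the decoder of Theorem 6 finds it. ∎
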